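\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\P}{\mathcal{P}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
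\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Real curves in abelian surfaces]{Real curves in abelian surfaces:\\ asymptotic enumeration of curves passing through points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic number of real curves of genus $g\geq 4$ and class $m\beta$ through $g$ generic real points of a real abelian surface, as $m\to\infty$. The curves are counted without signs. Their number is $(c+o(1))m^{4g-6}$, where $c$ is a positive factor governed by congruence conditions on $m$. Up to a power-saving error, it does not change when the points move in their components. On a generic surface almost all these curves come from tropical curves, although neither the surface nor the points are degenerated. We deduce that Blomme's tropical refined invariants are, to leading order, signed counts of real curves by their quantum index.
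\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection*{Curves in abelian surfaces}
An abelian surface contains finitely many curves of genus $g$ and given class through $g$ generic points. J.~Bryan and N.~C.~Leung \cite{BL} counted them in primitive classes. T.~Nishinou \cite{Ni} proved a correspondence theorem with tropical curves in a real torus. T.~Blomme \cite{B1} computed the resulting multiplicity, and showed that its Block--G\"ottsche refinement \cite{BG} yields invariants $BG_{g,C}(q)$. He then solved the complex problem in all classes by a multiple cover formula \cite{B3,B4}. For fixed $g\geq4$, the complex count in the class $m\beta$ has order $m^{6g-8}$. This paper is about the same problem over $\RR$.

\subsubsection*{Real enumerative geometry}
The number of real curves through real points changes when the points move. There are two standard ways around this. The first is to count with signs, following J.-Y.~Welschinger \cite{W}. This gives lower bounds for every configuration, such as the logarithmic asymptotics of \cite{IKS2} for rational curves in toric surfaces, or the bounds of \cite{KR} for K3 surfaces. In positive genus Welschinger's count is in general not invariant \cite{IKS1}. The second is to place the constraints close to a tropical limit, where the real solutions can be listed \cite{M1,AB}. How close they have to be depends on the degree, so this gives no information on a fixed surface when the degree grows.

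We fix the surface, allow all generic configurations, and use no signs. It turns out that the number of real solutions is invariant to leading order, and that tropical geometry computes it. A real abelian surface $A$ has a canonical logarithm map to a tropical torus $\TT A$. For most real solutions of large degree, the source curve is close to a maximally degenerate curve, and its image follows a tropical curve with small slopes and very long edges.

\subsubsection*{Refined invariants}
Blomme asked in \cite{B1} what the refined invariants mean in complex and in real geometry. On the complex side they are related to Gromov--Witten invariants with a $\lambda$-class; see Blomme and F.~Carocci \cite{BC}, and P.~Bousseau \cite{Bou} for the toric model. On the real side, the toric model is G.~Mikhalkin's count of oriented rational curves by quantum index \cite{M2}, for which I.~Itenberg and E.~Shustin \cite{IS} found analogues in genus one and two. We obtain an asymptotic interpretation of this kind for abelian surfaces, in every genus $g\geq4$.

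\subsubsection*{Method}
A curve in $A$ is described by its periods, which lie in a lattice. This point of view underlies the density and equidistribution of non-simple Jacobians \cite{CP,TT}, and the asymptotic count of covers of an elliptic curve \cite{EO}. The periods of a real curve have an imaginary part $G$ and a real part $\Phi$. For fixed $G$ we count the possible $\Phi$ with the o-minimal lattice point theorem of F.~Barroero and M.~Widmer \cite{BW}. The main step, Proposition~\ref{prop tail}, shows that large values of $G$ contribute little, along every boundary stratum of the real moduli space. Our lifting of tropical curves by plumbing and normalized differentials is close to that of L.~Lang \cite{La}.

\subsection{Results}

Let $A$ be an abelian surface over $\RR$, $\beta$ a real ample class, and $g\geq4$. Let $R_m(\P)$ be the number of real irreducible curves of geometric genus $g$ and class $m\beta$ through a generic configuration $\P$ of $g$ real points. The precise statements are in Section~\ref{sec statements}. All error terms are uniform in $\P$.

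\subsubsection{The number of real curves}

\begin{theom}[\ref{theo asymptotic}]
There is $\delta>0$ such that
$$R_m(\P)-R_m(\P')=O(m^{4g-6-\delta})$$
whenever $\P$ and $\P'$ lie in the same component $\kappa$ of $A(\RR)^g$. Moreover
$$R_m(\P)=\big(c_\kappa(m)+o(1)\big)\,m^{4g-6},$$
where $c_\kappa$ is a uniform limit of periodic functions and lies between two positive constants.
\end{theom}

\subsubsection{A correspondence without degeneration}
The next two results assume that $\TT A$ is generic in the sense of \cite{B1}. This holds for instance when $A$ has Picard number one.

\begin{theom}[\ref{theo correspondence}]
Up to $o(m^{4g-6})$ exceptions on each side, the real solutions are in bijection with the tropical curves through $\Log\P$ endowed with an admissible ribbon structure. The factor $c_\kappa(m)$ is a convergent sum of volumes of polytopes, indexed by combinatorial types of tropical curves.
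\end{theom}

\subsubsection{A real meaning of the refined invariants}
Every tropical abelian surface $\TT A=\RR^2/\Lambda$ is a component of the real locus of $A=(\CC^*)^2/e^{\Lambda}$. Consider the halves of dividing real curves of class $2m\beta$ whose boundary lies in $\TT A$ and passes through $\P$. Let $H_m(q)$ be their count with Mikhalkin's sign, where the exponent of $q$ is the quantum index. Let $Q$ be the tropical class of $\beta$.

\begin{theom}[\ref{theo refined}]
In the $\ell^1$-norm on coefficients,
$$H_m(q)=2^g\,(q^{1/2}-q^{-1/2})^{2g-2}\,BG_{g,mQ}(q)+o(m^{4g-6}).$$
\end{theom}

The main term has order exactly $m^{4g-6}$, and Section~\ref{sec examples} evaluates it. We do not treat genus $g\leq3$, or configurations containing pairs of conjugate points.

\subsection{Plan of the paper}
\begin{itemize}[label=-]
\item Section~\ref{sec real} describes real curves by their periods, and estimates the periods near the boundary of the moduli space.
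\item Section~\ref{sec tropical} defines the real multiplicity of a tropical curve and lifts tropical curves with long edges.
\item Section~\ref{sec problem} sets up the counts and states the theorems, which are proved in Section~\ref{sec proofs}.
\item Section~\ref{sec examples} gives explicit formulas.
\end{itemize}
The constants implied by $O(\cdot)$ and $\ll$ depend only on $A$, $\beta$ and $g$, unless indicated by a subscript. They never depend on $m$ or $\P$.

\section{Real abelian surfaces}
\label{sec real}

\subsection{The tropical torus}

Write $A=\CC^2/\Pi$, with real structure given by complex conjugation and coordinates $z=x+iy$. After a real change of coordinates, $\Pi\cap i\RR^2=2\pi i\ZZ^2$. Every $\lambda\in\Pi$ then has $\im\lambda\in\pi\ZZ^2$, and $\Lambda=\re\Pi$ is a lattice in $\RR^2$. The real part defines a map
$$\Log:A\longrightarrow\TT A=\RR^2/\Lambda.$$
Define $\chi:\Lambda\to\FF_2^2$ by $\chi(\re\lambda)=\im\lambda/\pi$. Its kernel is $\Lambda_0=\Pi\cap\RR^2$.

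A class $\beta\in H_2(A,\ZZ)$ is \emph{real} if conjugation sends it to $-\beta$. Its \emph{tropical class} is the matrix
$$Q=\Big(\frac1{2\pi}\int_\beta dx_a\wedge dy_b\Big)_{a,b}\in\RR^2\otimes\RR^2.$$
For a holomorphic curve, $2\pi Q$ is the Gram matrix of the harmonic forms $dx_1,dx_2$. Hence $Q$ is symmetric and positive definite when $\beta$ is ample. It is the matrix denoted by $CS^T$ in \cite{B1}.

\begin{lem}\label{lem class}
A real class is determined by $Q$. Moreover $Q\in\Lambda\otimes\ZZ^2$, and $(\chi\otimes1)(Q)\in\FF_2^2\otimes\FF_2^2$ is symmetric.
\end{lem}

\begin{proof}
The forms $dx_1\wedge dx_2$ and $dy_1\wedge dy_2$ are invariant under conjugation, so they vanish on $\beta$. This proves the first claim. Since $dx_1\wedge dx_2$ vanishes, we can write $\beta=\sum_j\lambda_j\wedge2\pi ie_j$, with $\lambda_j\in\Pi$ and $(e_1,e_2)$ the standard basis. Then $Q=\sum\re\lambda_j\otimes e_j$. The vanishing of $dy_1\wedge dy_2$ reads $\sum\det(\im\lambda_j,e_j)=0$, which gives the last claim.
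\end{proof}

From now on $\beta$ is real and ample. We say that $\TT A$ is \emph{generic} if $Q_{11},Q_{12},Q_{22}$ are linearly independent over $\QQ$. The elements of $\Lambda\otimes\QQ^2$ are the matrices $QX$ with $X$ rational. So genericity means that the only symmetric ones are the multiples of $Q$, which is the condition used in \cite{B1}. A symmetric element gives a rational Hodge class, so Picard number one implies genericity.

\subsection{Periods of real curves}

A \emph{real pointed curve} is a smooth connected curve $\Sigma$ of genus $g$, with an antiholomorphic involution $\sigma$ and $g$ distinct fixed points $\p=(p_1,\dots,p_g)$. The anti-invariant classes form a primitive Lagrangian sublattice $H^-\subset H_1(\Sigma)$. Homology has integer coefficients unless stated otherwise.

\begin{defi}
A \emph{period datum} is a pair of homomorphisms
$$G:H^-\to\ZZ^2,\qquad \Phi:H_1(\Sigma,\p)/H^-\to\RR^2.$$
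A $\CC^2$-valued holomorphic form $\omega$ \emph{has periods} $(G,\Phi)$ if
$$\int_c\omega=\Phi(c)+\pi i\,G(c-\sigma c)\qquad\text{for all }c\in H_1(\Sigma,\p).$$
\end{defi}

Such a form satisfies $\sigma^*\omega=\bar\omega$, and its periods on $H^-$ are $2\pi iG$. The homomorphisms $\Phi$ form a vector space of dimension $4g-2$.

Let $(a_j)$ be a basis of $H^-\otimes\QQ$, and choose rational cycles $b_j$ with $b_j\cdot a_k=\delta_{jk}$. Set
$$G_j=G(a_j),\qquad F_j=\Phi(b_j),\qquad \langle\Phi,G\rangle=\sum_{j=1}^gF_j\otimes G_j.$$
The last matrix does not depend on these choices. If $\omega$ has periods $(G,\Phi)$, the bilinear relations give
\begin{equation}\label{eq bilinear}
\langle\Phi,G\rangle_{ab}=\frac1{2\pi}\int_\Sigma\re\omega_a\wedge\im\omega_b ,
\end{equation}
which is symmetric. We put
$$\Hyp_G=\{\Phi:\langle\Phi,G\rangle\text{ is symmetric}\},\qquad \E_{G,m}=\{\Phi:\langle\Phi,G\rangle=mQ\}.$$
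If $G\neq0$ then $\Hyp_G$ has dimension $4g-3$. The affine space $\E_{G,m}$ is empty unless $G$ has rank two, and then it has dimension $4g-6$.

Let $\P=(P_1,\dots,P_g)\in A(\RR)^g$. If $\partial c=\sum n_ip_i$, put $\P(c)=\sum n_iP_i\in A$. By Lemma~\ref{lem class} and \eqref{eq bilinear}, the real maps $f:\Sigma\to A$ of class $m\beta$ with $f(p_i)=P_i$ correspond, through $\omega=df$, to the forms whose periods satisfy
\begin{align}
\Phi(c)+\pi i\,G(c-\sigma c)&=\P(c)\quad\text{in $A$, for all }c, \tag{A}\label{eq A}\\
\langle\Phi,G\rangle&=mQ. \tag{B}\label{eq B}
\end{align}

\subsection{Degenerating real curves}
\label{sec pieces}

Let $\Sigma_0$ be a stable real curve of genus $g$ with $g$ real marked points, and let $\Gamma$ be its dual graph. Its nodes may be real with real branches, real with conjugate branches, or conjugate in pairs. The involution acts on the Kuranishi family of $\Sigma_0$. Near the node $e$, the family is a \emph{neck}
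$$z_ez'_e=t_e,\qquad |z_e|,|z'_e|<1,$$
and we choose these coordinates compatibly with $\sigma$. We shrink the base so that $|t_e|<1/16$, and put $\ell_e=-\log|t_e|$.

For an oriented edge $e$, orient the vanishing cycle $\delta_e$ so that $c_e=c\cdot\delta_e$ counts the passages of $c$ through the neck in the direction of $e$. On a smooth real fibre, $\ell_{\sigma e}=\ell_e$ and $\sigma\delta_e=-\delta_{\sigma e}$.

We use the o-minimal structure $\RR_{\mathrm{an},\exp}$ \cite{DM}. See \cite{vdD} for cell decomposition, definable choice and uniform finiteness.

\begin{lem}\label{lem pieces}
There are finitely many connected definable sets $U$, called \emph{pieces}, each relatively compact in the real part of the base of such a family and parametrizing smooth curves without automorphisms, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each real pointed curve without complex automorphisms lies over exactly one point of one piece.
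\item On each piece, every $t_e$ stays in a fixed sector and the order of the $\ell_e$ is fixed. In particular $H_1(\Sigma,\p)$ and the action of $\sigma$ are trivialized.
\item The sets $Z_U(G,\Phi)\subset U$ of curves carrying a form with periods $(G,\Phi)$ belong to one definable family.
\end{enumerate}
\end{lem}

\begin{proof}
The stack $\overline{\mathcal M}_{g,g}$ is proper. Hence any sequence of real pointed curves has a subsequence converging, together with its involutions, to a stable real curve (compare \cite{Se}). So finitely many relatively compact polydiscs contain all real pointed curves in their real parts. Their maps to the coarse moduli space are restrictions of analytic maps. A pointed curve without automorphisms has at most one real structure, so definable choice gives (i). Cell decomposition gives (ii).

Let $\eta$ be a holomorphic section of the relative dualizing sheaf. By the Picard--Lefschetz formula,
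\begin{equation}\label{eq log}
\int_c\eta+\sum_ec_e\Big(\frac1{2\pi i}\int_{\delta_e}\eta\Big)\log t_e
\end{equation}
is single-valued. Expanding $\eta$ on the necks shows that it is bounded, so it is holomorphic on the base. The periods of a frame of the Hodge bundle are therefore definable on $U$. This gives (iii), where $G$ is allowed to take real values in the family.
\end{proof}

Given $G$, we define the \emph{slope} of an oriented edge and a linear map $D$ by
$$v_e=\tfrac12G(\delta_e-\sigma\delta_e)\in\tfrac12\ZZ^2,\qquad (D\ell)(c)=\sum_ec_e\ell_ev_e.$$
The slopes are balanced at every vertex, and $v_{\sigma e}=v_e$. If $\ell$ is $\sigma$-invariant, then $D\ell$ vanishes on $H^-$ and
\begin{equation}\label{eq D}
\langle D\ell,G\rangle=\sum_e\ell_e\,v_e\otimes v_e .
\end{equation}

\begin{lem}\label{lem estimates}
For each piece there is a basis $(a_j)$ of $H^-\otimes\QQ$, consisting of integral classes, such that the periods of any real map of class $m\beta$ from a curve of this piece satisfy:
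\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $\ell_e|v_e|^2\ll m$ for all $e$, and $\Phi=D\ell+O(\sqrt m)$;
\item $|G_j|\ll m$ and $(1+|G_j|)\,|F_j|\ll m$ for all $j$;
\item each $v_e$ lies in the span of those $G_j$ with $|G_j|\ll\sqrt{m/\ell_e}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega$ be a holomorphic form with $L^2$-norm $\|\omega\|$. On the neck $e$, write $\omega=(w_e+\sum_{n\neq0}\gamma_nz^n)\,dz/z$. The terms are orthogonal, so $\ell_e|w_e|^2\ll\|\omega\|^2$. By Cauchy--Schwarz, $\sum\gamma_nz^n/n=O(\|\omega\|)$ on the region $|z|,|z'|\leq1/2$. Outside these regions the fibres form a relatively compact family, and the mean value inequality gives $|\omega|\ll\|\omega\|$. As $\arg t_e$ is bounded, every fixed class $c$ satisfies
\begin{equation}\label{eq neck}
\int_c\omega=\sum_ec_e\ell_ew_e+O(\|\omega\|).
\end{equation}
For $\omega=df$ we have $\|\omega\|^2\ll m$ and $\re w_e=v_e$, which gives (E1). Since $2\pi iw_e\in\Pi$, either $w_e=0$ or $|w_e|\gg1$. Thus $\ell_e|w_e|\ll m$, and the period of any fixed class is $O(m)$.

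Now give $H_1(\Sigma,\RR)$ the Hodge norm, dual to the $L^2$-norm on harmonic forms. It is $\sigma$-invariant and self-dual for the intersection form, and $H_1(\Sigma)$ has covolume one. Choose a spanning tree of $\Gamma$ of minimal total length; this uses only the order of the $\ell_e$. An edge $e$ outside the tree is a longest edge of its fundamental cycle. Let $\tilde e$ be a lift of this cycle to $\Sigma$. The estimates above give
$$\|\delta_e\|\ll\ell_e^{-1/2},\qquad\|\tilde e\|\ll\ell_e^{1/2}.$$
Cycles coming from the normalized components of $\Sigma_0$ have norm $O(1)$. We obtain a basis $h_1,\dots,h_{2g}$ of $H_1(\Sigma)$ with $\prod\|h_k\|\ll1$.

Expand $h_1\wedge\dots\wedge h_{2g}$ using $2h=(h+\sigma h)+(h-\sigma h)$. Some term is nonzero, so there are signs for which the classes $d_k=h_k\pm\sigma h_k$ are independent. They satisfy $\prod\|d_k\|\ll1\leq\|d_1\wedge\dots\wedge d_{2g}\|$. Hence the basis $(d_k^*)$ dual for the intersection form satisfies
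$$\|d_k^*\|\leq\prod_{l\neq k}\|d_l\|\ll\|d_k\|^{-1}.$$
Exactly $g$ of the $d_k$ are anti-invariant. Call them $a_j$, and take the corresponding dual vectors as $b_j$. Then
$$|G_j|\ll\sqrt m\,\|a_j\|,\qquad|F_j|\ll\sqrt m\,\|a_j\|^{-1},$$
and (E2) follows.

Finally, $\delta_e-\sigma\delta_e=\sum_jn_ja_j$, where $n_j=b_j\cdot(\delta_e-\sigma\delta_e)$ is a rational number depending only on the piece. If $n_j\neq0$, then $1\ll\|b_j\|\,\|\delta_e\|$, so $\|a_j\|\ll\ell_e^{-1/2}$. This proves (E3).
\end{proof}

\section{Tropical curves and their real lifts}
\label{sec tropical}

\subsection{Regular tropical curves}

A \emph{marked graph} is a connected trivalent graph $\Gamma$ of genus $g$ with $g$ labelled legs. It has $3g-2$ vertices and $4g-3$ edges. A \emph{type} $(\Gamma,u)$ assigns slopes $u_e\in\ZZ^2$ to the oriented edges, and slope $0$ to the legs, so that every vertex is balanced. A tropical curve of this type consists of lengths $\ell_e>0$ and a map to $\TT A$ with these slopes. Its class is $\sum\ell_eu_e\otimes u_e$. It passes through $\Log\P$ if the $i$-th leg is mapped to $\Log P_i$.

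For $c\in H_1(\Gamma,\p)$, homology relative to the legs, put $(D\ell)(c)=\sum c_e\ell_eu_e$.

\begin{defi}
A type, or a curve of this type, is \emph{regular} if $D$ is injective on $\RR^{4g-3}$.
\end{defi}

A regular type has no edge of slope zero. So the legs are attached to $g$ distinct vertices, which we call marked. At an unmarked vertex $V$ the slopes are not parallel, since otherwise sliding $V$ would give an element of $\ker D$. We write $m_V>0$ for the absolute value of the determinant of two of them. The outgoing slopes at any vertex are distinct, so a regular type has no automorphisms.

Suppose that $\TT A$ and the tropical configuration are generic. Then the regular curves through the configuration are the curves counted in \cite[\S4.1]{B1}, taken with their markings. It is shown there that these curves are trivalent, immersed and rigid, and that the complement of the marked points is a tree. Blomme's refined invariant is
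$$BG_{g,mQ}(q)=\sum_\Gamma\prod_V\frac{q^{m_V/2}-q^{-m_V/2}}{q^{1/2}-q^{-1/2}},$$
where $V$ runs over the $2g-2$ unmarked vertices.

\subsection{Real multiplicity}

Let $\Sigma_\Gamma$ be the stable curve with dual graph $\Gamma$ whose components are real lines with three real special points. The $t_e$ are coordinates on the base of its Kuranishi family $(\Sigma_t)$. If all $t_e$ are real and nonzero, the surface $\Sigma_t/\sigma$ is a thickening of $\Gamma$, with a disc for each vertex and a ribbon for each edge. Changing the sign of $t_e$ gives the ribbon $e$ a half twist. We therefore call the $2^{4g-3}$ orthants \emph{ribbon structures}.

In each orthant the $\delta_e$ span $H^-$, and $H_1(\Sigma_t,\p)/H^-=H_1(\Gamma,\p)$. A choice of slopes is the same as a choice of $G$, through $G(\delta_e)=u_e=v_e$. A tropical curve thus has a period datum $(G,\Phi)$, with $\Phi=D\ell$. If the type is regular, then $D$ is an isomorphism onto $\Hyp_G$, by \eqref{eq D} and a dimension count.

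The residue map $H^0(\Sigma_\Gamma,\omega_{\Sigma_\Gamma})\to H_1(\Gamma,\CC)$ is bijective. So for small $t$ there is a unique $\CC^2$-valued form $\omega_t$ with $\int_{\delta_e}\omega_t=2\pi iu_e$, and it is holomorphic in $t$. By uniqueness, $\sigma^*\omega_t=\bar\omega_t$ for real $t$. By \eqref{eq log},
\begin{equation}\label{eq plumbing}
\int_c\omega_t=-\sum_ec_eu_e\log t_e+h_c(t),\qquad h_c\text{ holomorphic at }0.
\end{equation}

\begin{defi}
Consider a regular tropical curve of class $mQ$ through $\Log\P$. A ribbon structure is \emph{admissible} if the period datum of the curve satisfies \eqref{eq A} for the corresponding involution. The \emph{real multiplicity} $m^\RR_\Gamma$ is the number of admissible ribbon structures.
\end{defi}

This is the analogue of Mikhalkin's real multiplicity \cite{M1}, and it is computed by linear algebra over $\FF_2$. The point $\P(c)-\Phi(c)$ of $A$ is real and lies in the kernel of $\Log$. It therefore equals $\pi iS_*(c)$ for a unique homomorphism $S_*:H_1(\Gamma,\p)\to\FF_2^2$. A ribbon structure $s\in\FF_2^{4g-3}$ defines $S_s(c)=G(c-\sigma c)\bmod2$, and it is admissible exactly when $S_s=S_*$. Taking imaginary parts in \eqref{eq plumbing} gives
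\begin{equation}\label{eq twist}
S_s-S_{s'}=D(s-s')\bmod2 .
\end{equation}

\begin{lem}\label{lem odd}
Suppose that the legs of a type are attached to distinct vertices, that the complement of these vertices and legs is a tree, and that all $m_V$ are odd. Then the type is regular, and each of its curves of class $mQ$ through $\Log\P$ has $m_\Gamma^\RR=1$.
\end{lem}

\begin{proof}
Let $Ds=0$ modulo $2$. Then there is a function $X$ from the vertices to $\FF_2^2$ which vanishes at the marked vertices and changes by $s_eu_e$ along $e$. If $X\neq0$, its support spans a forest. Some vertex $V$ of the support then has two edges leading to zeros of $X$. So $X(V)$ is a multiple of two slopes which are independent modulo $2$, a contradiction. Hence $X=0$ and $s=0$. Thus $D$ is injective modulo $2$, and the type is regular.

By \eqref{eq twist}, the $2^{4g-3}$ maps $S_s$ are distinct. Take a symplectic basis with $a_j\in H^-$. The form $\im\omega_{t,1}\wedge\im\omega_{t,2}$ is $\sigma$-invariant, so its integral is zero. This says that $S_s$ lies in the hyperplane
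$$\sum_j\det\big(S(b_j),G(a_j)\big)=0$$
of $\FF_2^{4g-2}$. The $S_s$ therefore fill this hyperplane. It contains $S_*$ by Lemma~\ref{lem class}, because $S_*=\chi\circ\Phi$ on cycles.
\end{proof}

\subsection{Lifting}

\begin{lem}\label{lem lifting}
For each regular type there are constants $L<L'$ with the following property. Consider a curve of this type and of class $mQ$ through $\Log\P$, with all lengths at least $L'$, and an admissible ribbon structure. Then the corresponding orthant contains exactly one $t$ with all $|t_e|\leq e^{-L}$ such that $\omega_t$ has the same periods as the tropical curve. Integrating $\omega_t$ gives a real map $\Sigma_t\to A$ of class $m\beta$ through $\P$, called the \emph{lift}.
\end{lem}

\begin{proof}
Use the coordinates $\ell_e=-\log|t_e|$ on the orthant. The real periods of $\omega_t$ lie in $\Hyp_G$, which is the image of $D$. By \eqref{eq plumbing} they equal $D(\ell+\psi(t))$, with $\psi$ real analytic at $0$. We must solve $\ell=\ell^0-\psi(t)$, where $\ell^0$ is the vector of tropical lengths. For large $L$, the map $\ell\mapsto\psi(t)$ is bounded and $\frac12$-Lipschitz on $[L,\infty)^{4g-3}$. Take $L'>L+\sup|\psi|$ and apply the contraction principle. The resulting form satisfies \eqref{eq A} and \eqref{eq B}.
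\end{proof}

\begin{lem}\label{lem tropical estimates}
Fix a marked graph and an order of the edge lengths. For a suitable basis $(a_j)$, the period data of the tropical curves of class $mQ$ satisfy \textup{(E1)--(E3)}.
\end{lem}

\begin{proof}
Property (E1) follows from $\sum\ell_eu_e\otimes u_e=mQ$. Take a minimal spanning tree. Let the $a_j$ be the vanishing cycles of the edges outside it, and the $b_j$ their fundamental cycles. Let $\ell_j$ be the length of the $j$-th such edge, which is a longest edge of $b_j$. Then
$$|G_j|\ll\sqrt{m/\ell_j},\qquad|F_j|\ll\min\big(m,\sqrt{m\ell_j}\big).$$
Each $u_e$ is a signed sum of the $G_j$ with $e\subset b_j$, and these have $\ell_j\geq\ell_e$. This gives (E3).

It remains to bound the slopes by $O(m)$. Let $\xi$ be a linear form which is integral on $\Lambda$. Decompose the flow $\xi(u)$ into cycles $c$ following its direction, with weights $w_c>0$. Each $\xi(\Phi(c))$ is a positive integer, so every edge $e_0$ satisfies
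$$|\xi(u_{e_0})|\leq\sum_cw_c\leq\sum_cw_c\,\xi(\Phi(c))=\sum_e\ell_e\,\xi(u_e)^2=mQ(\xi,\xi).\qedhere$$
\end{proof}

\section{Enumerative problem and counts}
\label{sec problem}

\subsection{Enumerative problem}

Irreducible curves of geometric genus $h$ in an abelian surface move in families of dimension at most $h$; see \cite{DS}. For each $m$, there is therefore a dense Zariski open set of configurations $\P\in A^g$ with the following properties:
\begin{itemize}[label=-]
\item there are finitely many maps of class $m\beta$ from smooth pointed curves of genus $g$ with $p_i\mapsto P_i$;
\item these maps are birational onto their images, and the $P_i$ are smooth points of the images;
\item their pointed sources have no automorphisms.
\end{itemize}
For the last two items, note that each curve has only finitely many points which lie over a singular point or are fixed by a nontrivial automorphism. We call such configurations \emph{generic}. They have full measure in $A(\RR)^g$.

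For generic $\P\in A(\RR)^g$, the real maps among these are the \emph{real solutions}, and $R_m(\P)$ is their number. By Section~\ref{sec real},
\begin{equation}\label{eq count}
R_m(\P)=\sum_U\ \sum_{(G,\Phi)\text{ satisfying }\eqref{eq A},\eqref{eq B}}\#Z_U(G,\Phi).
\end{equation}
The sets in this sum are finite. By Lemma~\ref{lem pieces} and uniform finiteness, their cardinalities are $O(1)$.

\subsection{Refined count}

Assume here that $\Pi=\Lambda\oplus2\pi i\ZZ^2$. Then $\TT A$ is the identity component of $A(\RR)$, and it is the kernel of the map $\Arg:A\to\RR^2/2\pi\ZZ^2$ given by the imaginary part. Let $\P\in(\TT A)^g$.

A \emph{half} is a real solution $f:\Sigma\to A$ such that $f(\Sigma^\sigma)\subset\TT A$ and $\Sigma\setminus\Sigma^\sigma$ is disconnected, together with the closure $\Sigma^+$ of one of the two components. We follow \cite{M2}, up to normalization. The \emph{quantum index} of a half is the degree of $\Arg\circ f$ on $\Sigma^+/\partial\Sigma^+$:
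$$k=\frac1{4\pi^2}\int_{\Sigma^+}dy_1\wedge dy_2\in\ZZ.$$
Let $\rho$ be the degree of the Gauss map $[dz_1:dz_2]:\partial\Sigma^+\to\RR P^1$. The \emph{sign} of the half is $(-1)^{g-1-\rho/2}$ if $\rho$ is even, and $0$ otherwise. We set
$$H_m(q)=\sum\sgn(\Sigma^+)\,q^{k(\Sigma^+)},$$
where the sum runs over the halves of class $2m\beta$ through $\P$.

\subsection{Statement of the results}
\label{sec statements}

In the three theorems, $g\geq4$, the configurations are generic for the class being counted, and the error terms are uniform in the configurations.

\begin{theo}\label{theo asymptotic}
Let $A$ be any real abelian surface, $\beta$ a real ample class, and $\kappa$ a component of $A(\RR)^g$.
\begin{enumerate}[label=(\roman*)]
\item There is $\delta=\delta(g)>0$ such that $R_m(\P)-R_m(\P')=O(m^{4g-6-\delta})$ for $\P,\P'\in\kappa$.
\item There is a uniform limit $c_\kappa$ of periodic functions of $m$ such that, for $\P\in\kappa$,
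$$R_m(\P)=\big(c_\kappa(m)+o(1)\big)m^{4g-6}.$$
\item One has $1\ll c_\kappa(m)\ll1$.
\end{enumerate}
Parts (i) and (ii) also hold for the solutions of each fixed topological type of $(\Sigma,\sigma,\p)$.
\end{theo}

For $G$ of rank two, let $\L_G$ be the group of those $\Phi$ with values in $\Lambda_0$ and $\langle\Phi,G\rangle=0$. It is a lattice of rank $4g-6$. For a regular type, let
$$\Delta_{\Gamma,u}=D\big(\RR_{>0}^{4g-3}\big)\cap\E_{G,1},$$
which is a bounded polytope. Let $n_{\Gamma,u}(m,\kappa)$ be the number of ribbon structures for which \eqref{eq A} and \eqref{eq B} have a common solution $\Phi$.

\begin{theo}\label{theo correspondence}
Assume that $\TT A$ is generic. After removing $o(m^{4g-6})$ elements from each side, lifting is a bijection between
\begin{itemize}[label=-]
\item the regular tropical curves of class $mQ$ through $\Log\P$ with an admissible ribbon structure, and
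\item the real solutions of class $m\beta$ through $\P$.
\end{itemize}
In particular,
$$R_m(\P)=\sum_\Gamma m^\RR_\Gamma+o(m^{4g-6}),\qquad c_\kappa(m)=\sum_{(\Gamma,u)\textup{ regular}}n_{\Gamma,u}(m,\kappa)\frac{\vol\Delta_{\Gamma,u}}{\covol\L_G}.$$
\end{theo}

\begin{theo}\label{theo refined}
Assume that $\Pi=\Lambda\oplus2\pi i\ZZ^2$, that $\TT A$ is generic, and that $\P\in(\TT A)^g$ is also generic for the tropical problem. Then, in the $\ell^1$-norm on coefficients,
$$H_m(q)=2^g(q^{1/2}-q^{-1/2})^{2g-2}BG_{g,mQ}(q)+o(m^{4g-6}).$$
Up to the same error, the unsigned number of halves is $2^{3g-2}$ times the number of tropical curves of class $mQ$ through $\P$, counted without multiplicities.
\end{theo}

\section{Proof of the results}
\label{sec proofs}

\subsection{Large imaginary periods are rare}

Fix either a piece, or a marked graph with a ribbon structure and an order of the edge lengths. Take the basis $(a_j)$ given by Lemma~\ref{lem estimates} or Lemma~\ref{lem tropical estimates}, and put $|G|=\max|G_j|$.

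Call a period datum \emph{$m$-bounded} if $\Phi(c)=\Log\P(c)$ in $\TT A$ for all $c$, if \eqref{eq B} holds, and if (E1)--(E3) hold for some positive $\sigma$-invariant lengths $\ell$. The data of the real solutions and of the tropical solutions are $m$-bounded.

\begin{prop}\label{prop tail}
There is $\varepsilon=\varepsilon(g)>0$ such that, for all $T\geq1$, the number of $m$-bounded data with $|G|\geq T$ is $O(m^{4g-6}T^{-\varepsilon})$.
\end{prop}

Write $\Phi=(F,W)$, where $F=(F_j)$ and $W\in(\RR^2)^{g-1}$ lists the values of $\Phi$ on fixed paths from $p_1$ to the other marked points. Each $F_j$ lies in a fixed lattice, and $W$ lies in a coset of $\Lambda^{g-1}$. Nonzero slopes have length at least $1/2$, so (E1) gives
\begin{equation}\label{eq displacement}
\ell_e|v_e|\ll\min\big(m,\sqrt{m\ell_e}\big),\qquad|\Phi|\ll m .
\end{equation}
By (E2) we may assume $T\ll m$.

We first show that when $G$ is large, the marked points nearly satisfy a linear relation. It is an approximate form of the tropical Menelaus relation used in \cite{M2,B1}.

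\begin{lem}\label{lem slab}
There is $\varepsilon_1=\varepsilon_1(g)>0$ such that, for fixed $(G,F)$ with $|G|\geq T$, at most $O(m^{2g-2}T^{-\varepsilon_1})$ values of $W$ give an $m$-bounded datum.
\end{lem}

\begin{proof}
By \eqref{eq displacement} we may assume that $T$ is large. Put $K=4g-2$ and $\theta_i=T^{K^{-i}/2}$ for $1\leq i\leq K$. The intervals $(\theta_i,\theta_i^K]$ are disjoint, and $\Gamma$ has fewer than $K$ edges. So one of them, say $(\theta,\theta^K]$, contains no $|v_e|$. The choice of $\theta$ depends only on $G$ and $T$.

Keep the edges with $0<|v_e|\leq\theta$ and contract all the others. This gives a balanced graph $\Gamma'$ with an action of $\sigma$. Let $D'$ be the part of $D$ coming from its edges. A contracted edge has $\ell_e|v_e|\ll m\theta^{-K}$ by (E1). Also $\sqrt m\ll m\theta^{-K}$, since $\theta^K\leq\sqrt T$. Hence
\begin{equation}\label{eq approx}
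\Phi=D'\ell+O(m\theta^{-K}).
\end{equation}

We claim that $\dim H_1(\Gamma',\RR)^\sigma<g$. Otherwise $\Gamma'$ has genus $g$ and $\sigma$ acts trivially on its homology. The vanishing cycles of its edges are then anti-invariant and span $H^-\otimes\QQ$. Their images under $G$ are the slopes of $\Gamma'$. This gives $T\leq|G|\ll\theta\leq\sqrt T$, which is false for large $T$.

Let $I'$ be the image under $D'$ of all real $\sigma$-invariant vectors. We claim that $I'$ does not contain all the vectors $(0,W)$. This is clear if $\Gamma'$ has no edges. Otherwise, suppose that $D'\lambda=(0,W)$. Then there is a function $X$ from the vertices of $\Gamma'$ to $\RR^2$, unique up to a constant, which changes by $\lambda_ev_e$ along each edge $e$. The entries of $W$ are the $X(p_i)-X(p_1)$. The function $X$ is $\sigma$-invariant, because $X\circ\sigma-X$ is constant and vanishes at $p_1$.

The moment $\alpha_e=\det(v_e,X)$ takes the same value at both ends of $e$. By balancing, $\alpha$ is a cycle, and it is $\sigma$-invariant. For each $i$, choose an edge $e_i$ at the vertex carrying $p_i$. If every $W$ occurred, the points $X(p_1),\dots,X(p_g)$ could be prescribed freely. Since $v_{e_i}\neq0$, the $g$ numbers $\alpha_{e_i}$ could then be prescribed freely too. This contradicts the first claim.

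The space $I'$ is spanned by fewer than $K$ integer vectors of size $O(\theta)$. By Cramer's rule, its annihilator is spanned by integer linear forms of size $O(\theta^{K-1})$. By the second claim, one of these forms involves $W$. By \eqref{eq approx}, its value on $(F,W)$ is $O(m/\theta)$. So $W$ lies in a slab of width $O(m/\theta)$ determined by $(G,F)$, inside a ball of radius $O(m)$. This leaves $O(m^{2g-2}/\theta)$ lattice points, and we can take $\varepsilon_1=K^{-K}/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop tail}]
By dyadic summation it suffices to count the data with $T\leq|G|<2T$. By (E2), the number of possibilities for one pair $(G_j,F_j)$ is
\begin{equation}\label{eq pair}
\ll\sum_{|G_j|<2T}\Big(1+\frac m{1+|G_j|}\Big)^2\ll m^2\log2T .
\end{equation}

Let $e'$ be a longest edge with nonzero slope. Let $e''$ be a longest edge whose slope is not a multiple of $v_{e'}$. Let $\tau_1\leq\tau_2$ be the numbers $\sqrt{m/\ell_{e'}}$ and $\sqrt{m/\ell_{e''}}$, truncated to the interval $[1,\sqrt m]$. When one of these edges does not exist, we use the value $\sqrt m$.

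By (E1) and \eqref{eq displacement}, the $F_j$ and the entries of $W$ lie in a centred rectangle with sides $O(m/\tau_1)$ and $O(m/\tau_2)$. Its long side is parallel to $v_{e'}$, which leaves boundedly many directions once $G$ is known. Restrict $\tau_1$ and $\tau_2$ to dyadic ranges. For given $(G,F)$, the number of $W$ is then
\begin{equation}\label{eq box}
\ll\big(m^2/\tau_1\tau_2\big)^{g-1}.
\end{equation}
We now count the pairs $(G,F)$ using the equation $\sum F_j\otimes G_j=mQ$. Below, $\eta>0$ is a small fixed number.

\smallskip
\emph{Case 1: $\tau_2<\sqrt m$.} By (E3) there are independent vectors $G_j,G_k$ with $|G_j|\ll\tau_1$ and $|G_k|\ll\tau_2$. Choose these two vectors and the $g-2$ other pairs. The equation determines $F_j$ and $F_k$. So there are
$$\ll(\tau_1\tau_2)^2m^{2g-4}(\log2T)^{g-2}$$
pairs $(G,F)$. By \eqref{eq box} and Lemma~\ref{lem slab}, the number of data is
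$$\ll m^{4g-6}(\log2T)^{g-2}\min\big((\tau_1\tau_2)^{3-g},\ (\tau_1\tau_2)^2T^{-\varepsilon_1}\big).$$
We have $g\geq4$ and $\min(a,b)\leq a^{3/4}b^{1/4}$, so the minimum is at most $(\tau_1\tau_2)^{-1/4}T^{-\varepsilon_1/4}$. The sum over the dyadic ranges converges, and this case contributes $O(m^{4g-6}T^{-\varepsilon_1/5})$.

\smallskip
\emph{Case 2: $\tau_1<\tau_2=\sqrt m$.} By (E3) there is $G_j\neq0$ with $|G_j|\ll\tau_1$. Put $\xi=\det(G_j,\cdot)$. Applying $\xi$ to the second factor of the equation gives
$$\sum_{k\neq j}\xi(G_k)F_k=mQ\xi\neq0 .$$
So $\xi(G_k)F_k\neq0$ for some $k$. Choose $G_j$ and the $g-2$ pairs with index different from $j$ and $k$. This determines the nonzero lattice vector $\xi(G_k)F_k$, whose size is polynomial in $m$. By the divisor bound there are $O(m^\eta)$ possibilities for $(\xi(G_k),F_k)$. There are then $O(m)$ possibilities for $G_k$, and $F_j$ is determined. By \eqref{eq pair} and \eqref{eq box}, the number of data is
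$$\ll\tau_1^2\,m^{2g-3+2\eta}\big(m^{3/2}/\tau_1\big)^{g-1}\ll m^{4g-6-(g-3)/2+2\eta}.$$

\smallskip
\emph{Case 3: $\tau_1=\sqrt m$.} All the $F_j$ are $O(\sqrt m)$. Two of them are independent, because $Q$ is invertible. Choose these two, in $O(m^2)$ ways, and the $g-2$ other pairs. The equation determines the two remaining vectors $G_j$. The number of data is
$$\ll m^{2}\cdot m^{2g-4+\eta}\cdot m^{g-1}=m^{4g-6-(g-3)+\eta}.$$

\smallskip
There are $O(\log m)$ dyadic ranges in Case 2. Since $g\geq4$, Cases 2 and 3 together contribute $O(m^{4g-6-1/4})$. As $T\ll m$, this is $O(m^{4g-6}T^{-1/4})$.
\end{proof}

\subsection{The asymptotic formula}

We use the following consequence of \cite[Theorem 1.3]{BW}. Consider a definable family of subsets of $\RR^d$, and a member $Y$ contained in a ball of radius $r\geq1$. Let $\L$ be a lattice whose nonzero vectors have length at least $\lambda>0$. Then any coset of $\L$ has
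\begin{equation}\label{eq BW}
\vol Y/\covol\L+O(r^{d-1})
\end{equation}
points in $Y$, where the constant depends only on the family and on $\lambda$. Adding affine isometric embeddings to the parameters, we may apply this uniformly to the slices of a definable family by $d$-dimensional affine subspaces.

\begin{proof}[Proof of Theorem~\ref{theo asymptotic}]
Fix a piece $U$ and a map $G$ of rank two. The solutions $\Phi$ of \eqref{eq A} form either the empty set or a coset of the lattice of $\Lambda_0$-valued homomorphisms. So the solutions of \eqref{eq A} and \eqref{eq B} form either the empty set or a coset of $\L_G$ in $\E_{G,m}$. Let $\nu_{U,G}(m)$ be $0$ in the first case and $1$ in the second.

Moving $\P$ inside $\kappa$ only translates $W$, which does not appear in \eqref{eq B}. So $\nu_{U,G}$ depends on $\P$ only through $\kappa$. It is periodic in $m$. Indeed, if \eqref{eq A} is solvable, the values of $\langle\Phi,G\rangle$ on its solutions form a coset of a finite index subgroup of $\Lambda\otimes\ZZ^2$.

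Choose $C$ such that all solutions satisfy $|\Phi|\leq Cm$. Let $N_U(G,\Phi)$ be the cardinality of $Z_U(G,\Phi)$ if this set is finite, and $0$ otherwise. This function is definable and bounded. Put
$$I_{U,G}(m)=\frac1{\covol\L_G}\int_{\Phi\in\E_{G,1},\ |\Phi|\leq C}N_U(G,m\Phi)\,d\Phi .$$
All the $\L_G$ lie in one fixed lattice. Apply \eqref{eq BW} to the level sets of $N_U$. It shows that $(U,G)$ contributes
$$\nu_{U,G}(m)\,I_{U,G}(m)\,m^{4g-6}+O(m^{4g-7})$$
to \eqref{eq count}, uniformly in $G$ and $\P$. With Proposition~\ref{prop tail} we get, for all $T\geq1$,
\begin{equation}\label{eq main}
\frac{R_m(\P)}{m^{4g-6}}=\sum_U\sum_{|G|<T}\nu_{U,G}(m)I_{U,G}(m)+O\Big(\frac{T^{2g}}m+T^{-\varepsilon}\Big).
\end{equation}
The sum does not depend on $\P\in\kappa$. Taking $T=m^{1/(2g+1)}$ proves (i).

For fixed $G$ and $\Phi$, the function $m\mapsto N_U(G,m\Phi)$ of a real variable is definable and integer-valued. It is therefore eventually constant. By dominated convergence, $I_{U,G}(m)$ has a limit $I_{U,G}$. Consider the periodic functions
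$$c_T(m)=\sum_U\sum_{|G|<T}\nu_{U,G}(m)I_{U,G}.$$
Let $T<T'$. Compare \eqref{eq main} for $T$ and for $T'$, and let $m$ tend to infinity in a residue class modulo a common period. This gives $c_{T'}-c_T=O(T^{-\varepsilon})$ everywhere. So $c_T$ converges uniformly to a bounded function $c_\kappa$, and \eqref{eq main} gives (ii). The topological type is constant on each piece, so the same argument applies to each topological type.

It remains to prove the lower bound in (iii). After a change of basis of $\ZZ^2$ we have $2|Q_{12}|\leq\min(Q_{11},Q_{22})$. Then $Q$ is a combination, with positive coefficients, of the tensor squares of $e_1$, $e_2$, $e_1+e_2$ and $e_1-e_2$. Choose signs $s_i$ for $i\in\ZZ/(g-1)$, not all equal. Consider the graph with vertices $V_i,V'_i$ and the following edges and slopes:
$$V_i\to V_i':\ e_1+s_ie_2,\qquad V'_i\to V_i:\ s_ie_2,\qquad V_i'\to V_{i+1}:\ e_1 .$$
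Attach a leg to each edge of the second kind and to one edge of the third kind. The complement of the marked points is a tree and all $m_V$ equal $1$, so Lemma~\ref{lem odd} applies. The polytope $\Delta_{\Gamma,u}$ is a nonempty open subset of $\E_{G,1}$.

The map $G$ is onto $\ZZ^2$. Hence the $\Phi\in\E_{G,m}$ with $\Phi(c)=\Log\P(c)$ for all $c$ form a nonempty coset of a fixed lattice of rank $4g-6$. Fix a closed ball in $\Delta_{\Gamma,u}$. For large $m$, its dilate by $m$ contains $\gg m^{4g-6}$ points of this coset. Each is a tropical curve through $\Log\P$ with all lengths $\gg m$. By Lemmas~\ref{lem odd} and~\ref{lem lifting}, each has a lift. These lifts have distinct periods, and only boundedly many can be isomorphic, since $\Sigma_\Gamma$ has finitely many automorphisms. So $c_\kappa(m)\gg1$ for large $m$. Since $c_\kappa$ is a uniform limit of periodic functions, the same bound holds for all $m$.
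\end{proof}

\subsection{The correspondence}

Genericity of $\TT A$ enters through the following lemma. Rationality refers to the lattice of $\ZZ^2$-valued homomorphisms.

\begin{lem}\label{lem thin}
Assume that $\TT A$ is generic. Let $I\subsetneq\Hyp_G$ be a rational subspace. Then $O_{G,I}(m^{4g-6-1/4})$ of the $m$-bounded data $(G,\Phi)$ have $\Phi$ within distance $O_{G,I}(m^{3/4})$ of $I$.
\end{lem}

\begin{proof}
The image of $I$ under $\Phi\mapsto\langle\Phi,G\rangle$ is a rational space of symmetric matrices. If it is a proper subspace, it does not contain $Q$. The distance from $I$ to $\E_{G,m}$ then has order $m$, and there are no such data for large $m$. Otherwise $I\cap\E_{G,m}$ has dimension $\dim I-3\leq4g-7$, and $\Phi$ is within $O_{G,I}(m^{3/4})$ of it. The count follows because $|\Phi|\ll m$ and $\Phi$ lies in a uniformly discrete subset of the $(4g-6)$-dimensional space $\E_{G,m}$.
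\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo correspondence}]
Fix $T$. Call a regular tropical curve of class $mQ$ through $\Log\P$ \emph{good} if its slopes have norm at most $T$ and its lengths are at least $m^{3/4}$.

A regular curve is determined by its marked graph and its period datum. By Lemma~\ref{lem tropical estimates} and Proposition~\ref{prop tail}, $O(m^{4g-6}T^{-\varepsilon})$ regular curves have a slope larger than $T$. The others belong to finitely many types. For each of these types and each edge $e$, apply Lemma~\ref{lem thin} to $I=D(\{\ell_e=0\})$. We find that the number of regular curves which are not good is
\begin{equation}\label{eq exceptions}
O(m^{4g-6}T^{-\varepsilon})+O_T(m^{4g-6-1/4}).
\end{equation}

For $m$ large in terms of $T$, Lemma~\ref{lem lifting} lifts every good curve with an admissible ribbon structure. An isomorphism between two such lifts preserves the long necks. It therefore identifies the marked graphs, the ribbon structures and the periods. Regular types have no automorphisms, so lifting is injective.

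We now bound the number of real solutions which are not such lifts. On each piece $|v_e|\leq C_1|G|$ for some constant $C_1$. By Proposition~\ref{prop tail}, we may discard the solutions with $|G|\geq T/C_1$. Fix one of the finitely many remaining pairs $(U,G)$. Let $I\subset\Hyp_G$ be the image under $D$ of the $\sigma$-invariant vectors. It is a rational subspace, and by (E1) every solution has $\Phi$ within $O(\sqrt m)$ of it. If $I\neq\Hyp_G$, Lemma~\ref{lem thin} allows us to discard these solutions.

Suppose that $I=\Hyp_G$, which has dimension $4g-3$. Then the dual graph has the maximal number $4g-3$ of edges, $\sigma$ preserves each edge, and $D$ is injective. In particular all $v_e$ are nonzero, so $\sigma$ reverses no edge. The centre of the family containing $U$ is therefore $\Sigma_\Gamma$, and $(\Gamma,v)$ is a regular type.

For a solution we can write $\Phi=D\ell^0$, and (E1) gives $\ell^0=\ell+O_T(\sqrt m)$. By Lemma~\ref{lem thin} we may discard the solutions with some $|\ell^0_e|<m^{3/4}$. For the others, and large $m$, positivity of $\ell_e$ forces $\ell_e^0\geq m^{3/4}$ and $\ell_e\geq m^{3/4}/2$. So $\ell^0$ defines a good tropical curve. The ribbon structure of the solution is admissible by \eqref{eq A}. By the uniqueness in Lemma~\ref{lem lifting}, the solution is its lift.

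The exceptions on both sides are thus bounded by \eqref{eq exceptions}. Letting $T$ tend to infinity slowly enough with $m$ gives the bijection.

Finally, fix a regular type and a ribbon structure. The curves for which this structure is admissible are the solutions of \eqref{eq A} in $m\Delta_{\Gamma,u}$. As before, the solutions in $\E_{G,m}$ form the empty set or a coset of $\L_G$, with periodic dependence on $m$. The argument following \eqref{eq main} shows that the series in the statement converges uniformly, and that it equals $m^{6-4g}\sum m_\Gamma^\RR+o(1)$. Its difference with $c_\kappa$ tends to zero and is a uniform limit of periodic functions. Hence this difference vanishes.
\end{proof}

\subsection{The refined count}

\begin{proof}[Proof of Theorem~\ref{theo refined}]
A real solution has at most two halves. By Theorem~\ref{theo correspondence} for the class $2m\beta$, it suffices to consider lifts of tropical curves.

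On a lift, the values of $\Arg$ on the two real arcs of the neck $e$ differ by $\pi$ times the slope of $e$. If the real locus maps to $\TT A$, all slopes are therefore even. Conversely, suppose that all slopes are even. Then $G$ is even, so every ribbon structure is admissible, and $\Arg$ vanishes on the real locus of every lift. The curves of class $2mQ$ with even slopes are obtained from the curves of class $mQ$ by doubling the slopes and halving the lengths.

Fix a curve of class $mQ$ and type $(\Gamma,u)$, and let $\omega_t$ have residues $2u_e$. The halves of its lifts correspond to the oriented thickenings of $\Gamma$. These are given by choosing a half-plane in each of the $3g-2$ components of $\Sigma_\Gamma$; the signs of the $t_e$ are then determined. This proves the statement on the unsigned count.

Fix such a choice. We compute $\rho$ and $k$ vertex by vertex, as in \cite{M2}. On an unmarked component we have, in a suitable real coordinate,
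$$\omega_0=2a\,\frac{dz}z+2b\,\frac{dz}{z-1},\qquad|\det(a,b)|=m_V .$$
The Gauss map of this component is an isomorphism. Let $\epsilon_V=\pm1$ be its degree on the boundary of the chosen half-plane. On a marked component the Gauss map is constant. The section $\omega_0$ vanishes nowhere, so the Gauss map is continuous on the family near $t=0$. Hence $\rho=\sum\epsilon_V$. There are $2g-2$ unmarked vertices, so the sign of the half is $\prod\epsilon_V$.

For every small $t$ in the orthant, integrating $\im\omega_t$ defines a map $\Sigma_t^+/\partial\Sigma_t^+\to\RR^2/2\pi\ZZ^2$. Its degree is constant, so we may compute $k$ as $t\to0$. On a neck, $\omega_t=(2u_e+O(|z|+|z'|))\,dz/z$. The region $|z|,|z'|\leq r$ therefore contributes $O(r)$ to the integral of $dy_1\wedge dy_2$, uniformly in $t$. So $k$ is the sum of the contributions of the half-planes.

A marked component contributes $0$. The map $(\arg z,\arg(z-1))$ sends the upper half-plane diffeomorphically onto a triangle of area $\pi^2/2$. So an unmarked component contributes
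$$\pm\frac{4m_V}{4\pi^2}\cdot\frac{\pi^2}2=\pm\frac{m_V}2 .$$
Both this sign and $\epsilon_V$ are reversed by changing the half-plane or the sign of $\det(a,b)$, and they depend on nothing else. Thus $k=\iota\sum\epsilon_Vm_V/2$ for a universal sign $\iota$.

The choices at the marked vertices give a factor $2^g$. As $\iota^{2g-2}=1$, the tropical curve contributes
$$2^g\sum_{\epsilon}\prod_V\epsilon_V\,q^{\iota\epsilon_Vm_V/2}=2^g\prod_V\big(q^{m_V/2}-q^{-m_V/2}\big).$$
This has bounded $\ell^1$-norm, so the exceptional tropical curves contribute $o(m^{4g-6})$. Summing over all tropical curves proves the theorem.
\end{proof}

\begin{rem}
For a lift, $H_1(\Sigma^+,\partial\Sigma^+)$ is generated by the arcs crossing the ribbons, and $\Arg$ sends them to the classes $2\pi u_e$. So the gcd $\delta_\Gamma$ of \cite{B1} is the divisibility of $\Arg_*$ on this group. The same proof gives Theorem~\ref{theo refined} for the halves of divisibility $d$ and Blomme's invariant $BG_{g,mQ,d}$ of curves of gcd $d$.
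\end{rem}

\section{Examples}
\label{sec examples}

We evaluate the main term of Theorem~\ref{theo refined} with two formulas of Blomme. Put $n=m^2\beta^2/2$ and $\{k\}=q^k-2+q^{-k}$. The formula for primitive classes \cite[\S6]{B1} and the refined multiple cover formula \cite{B3} combine to give
$$(q^{1/2}-q^{-1/2})^{2g-2}BG_{g,mQ}=g\sum_{r\mid mQ}r^{2g-2}\sum_{k_1l_1+\dots+k_{g-1}l_{g-1}=n/r^2}\ \prod_{i=1}^{g-1}l_i\,\{rk_i\}.$$
Here all variables are positive integers, and divisibility is taken in $\Lambda\otimes\ZZ^2$.

\begin{prop}\label{prop explicit}
Under the assumptions of Theorem~\ref{theo refined},
$$\frac{H_m(q)}{n^{2g-3}}=\frac{2^g\,g}{(2g-3)!}\sum_{r\mid mQ}r^{4-2g}\sum_{\substack{k_1,\dots,k_{g-1}\geq1\\ \gcd(k)\mid n/r^2}}\gcd(k)\prod_{i=1}^{g-1}\frac{\{rk_i\}}{k_i^2}+o(1).$$
\end{prop}

\begin{proof}
Fix $k=(k_i)$, and consider the sum of $\prod l_i$ over the solutions of $\sum k_il_i=N$. It vanishes unless $\gcd(k)$ divides $N$. In that case it is a Riemann sum, asymptotic to
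$$\frac{\gcd(k)\,N^{2g-3}}{(2g-3)!\,\prod k_i^2}.$$
It is always at most $N^{2g-3}\min(k)/\prod k_i^2$, because $l_i\leq N/k_i$ and any one $l_i$ is determined by the others. The series $\sum_k\min(k)/\prod k_i^2$ and $\sum_rr^{4-2g}$ converge. We conclude by dominated convergence.
\end{proof}

At $q=-1$ all the nonzero terms have the same sign, and the term $r=k_1=\dots=k_{g-1}=1$ is always present. So the $\ell^1$-norm of $H_m$ has order exactly $m^{4g-6}$.

\begin{expl}
Let $\beta$ be a principal polarization, and let $m$ run through the primes. Only the terms with $r=\gcd(k)=1$ survive in the limit. Put
$$L(q)=\sum_{k\geq1}\frac{\{k\}}{k^2}=\operatorname{Li}_2(q)+\operatorname{Li}_2(q^{-1})-\frac{\pi^2}3 ,$$
so that $L(e^{i\theta})=-\theta(2\pi-\theta)/2$ for $0\leq\theta\leq2\pi$. By M\"obius inversion,
$$\lim_{m\to\infty}\frac{H_m(q)}{m^{4g-6}}=\frac{2^g\,g}{(2g-3)!}\sum_{d\geq1}\frac{\mu(d)}{d^{2g-2}}\,L(q^d)^{g-1}.$$
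This limit depends neither on the generic torus nor on the points.
\end{expl}

\begin{expl}
Let $A$ be any real abelian surface with $\TT A$ generic. At $q=-1$, the refined multiplicity of a tropical curve is $\pm1$ if all $m_V$ are odd, and $0$ otherwise. Lemma~\ref{lem odd} and Theorem~\ref{theo correspondence} therefore give
$$R_m(\P)\geq\big|BG_{g,mQ}(-1)\big|-o(m^{4g-6})$$
when $\Log\P$ is tropically generic. By Theorem~\ref{theo asymptotic}(i), the inequality holds for every generic $\P$. Both sides have order $m^{4g-6}$. So the refined invariant at $q=-1$ is an asymptotic lower bound of Welschinger type in every genus $g\geq4$, and it is sharp up to a constant factor.
\end{expl}

\begin{thebibliography}{99}

\bibitem{AB} H.~Arg\"uz and P.~Bousseau, \emph{Real log curves in toric varieties, tropical curves, and log Welschinger invariants}, arXiv:2004.05124.

\bibitem{BW} F.~Barroero and M.~Widmer, \emph{Counting lattice points and o-minimal structures}, Int. Math. Res. Not. (2014), arXiv:1210.5943.

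\bibitem{BG} F.~Block and L.~G\"ottsche, \emph{Refined curve counting with tropical geometry}, Compos. Math. 152 (2016).

\bibitem{B1} T.~Blomme, \emph{Tropical curves in abelian surfaces I: enumeration of curves passing through points}, arXiv:2202.07250.

\bibitem{B3} T.~Blomme, \emph{Tropical curves in abelian surfaces III: pearl diagrams and multiple cover formulas}, arXiv:2205.07684.

\bibitem{B4} T.~Blomme, \emph{A short proof of the multiple cover formula for point insertions}, arXiv:2501.01274.

\bibitem{BC} T.~Blomme and F.~Carocci, \emph{Multiple cover formulas for abelian surfaces via correlated invariants}, arXiv:2512.08357.

\bibitem{Bou} P.~Bousseau, \emph{Tropical refined curve counting from higher genera and lambda classes}, Invent. Math. 215 (2019).

\bibitem{BL} J.~Bryan and N.~C.~Leung, \emph{Generating functions for the number of curves on abelian surfaces}, Duke Math. J. 99 (1999).

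\bibitem{CP} E.~Colombo and G.~P.~Pirola, \emph{Some density results for curves with non simple Jacobians}, Math. Ann. 288 (1990).

\bibitem{DS} T.~Dedieu and E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. 61 (2017).

\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

\bibitem{EO} A.~Eskin and A.~Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001).

\bibitem{IKS1} I.~Itenberg, V.~Kharlamov and E.~Shustin, \emph{Welschinger invariant and enumeration of real rational curves}, Int. Math. Res. Not. (2003).

\bibitem{IKS2} I.~Itenberg, V.~Kharlamov and E.~Shustin, \emph{Logarithmic equivalence of Welschinger and Gromov--Witten invariants}, Russian Math. Surveys 59 (2004).

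\bibitem{IS} I.~Itenberg and E.~Shustin, \emph{Real enumerative invariants relative to the toric boundary and their refinement}, arXiv:2401.06718.

\bibitem{KR} V.~Kharlamov and R.~R\u{a}sdeaconu, \emph{Counting real rational curves on K3 surfaces}, arXiv:1311.7621.

\bibitem{La} L.~Lang, \emph{Harmonic tropical morphisms and approximation}, Math. Ann. 377 (2020).

\bibitem{M1} G.~Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\RR^2$}, J. Amer. Math. Soc. 18 (2005).

\bibitem{M2} G.~Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. 219 (2017).

\bibitem{Ni} T.~Nishinou, \emph{Realization of tropical curves in abelian surfaces}, arXiv:2007.16148.

\bibitem{Se} M.~Sepp\"al\"a, \emph{Moduli spaces of stable real algebraic curves}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem{TT} S.~Tayou and N.~Tholozan, \emph{Equidistribution of Hodge loci II}, Compos. Math. 159 (2023).

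\bibitem{W} J.-Y.~Welschinger, \emph{Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry}, Invent. Math. 162 (2005).

\end{thebibliography}

\end{document}
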